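\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\BV}{\mathrm{BV}}
\newcommand{\SBV}{\mathrm{SBV}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}
\title{Strong solutions of the Mumford--Shah problem\\ in metric spaces
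\footnote{{\bf 2020 Mathematics Subject Classification}: 30L99, 49Q20, 31E05, 26B30.
\hfill\break {\it Keywords\,}: metric measure space, special function of bounded variation,
Mumford--Shah functional, jump set, density estimate, $p$-harmonic function}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Mumford--Shah problem with exponent $1<p<\infty$ in complete doubling
spaces with a Poincar\'e inequality. Weak ($\SBV$) solutions always exist, and they can
be approximated in energy by functions that are locally Lipschitz outside a closed set.
We show that the De Giorgi--Carriero--Leaci density estimate, which turns weak solutions
into strong ones, holds for quasiminimizers if and only if $p$-harmonic functions are uniformly
H\"older continuous with an exponent larger than $1-1/p$. For quadratic energies we obtain
strong solutions also at the critical exponent $1/2$. In particular, strong solutions exist for
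$p=2$ in all Carnot groups and compact $\RCD(K,N)$ spaces. In the plane with a measurable
coefficient $1\le w\le L$, they exist for all $w$ and all data precisely when $L\le 3+2\sqrt2$.
\end{abstract}

\section{Introduction}

Special functions of bounded variation ($\SBV$ functions) were invented in order to solve
free discontinuity problems. The model problem, due to Mumford and Shah \cite{MS}, is to minimize
\begin{equation}\label{eq:classical}
\int_{\Om\setminus K}w|\nabla u|^2\,dx+\HH^{n-1}(K)+\int_\Om|u-f|^2\,dx
\end{equation}
over relatively closed sets $K\subset\Om\subset\R^n$ and functions
$u\in W^{1,2}(\Om\setminus K)$, where $f$ is bounded and, classically, $w\equiv1$.
It is solved in two steps. First one replaces $K$ by the jump set $S_u$ of an $\SBV$
function, and Ambrosio's compactness theorem (see \cite{AFP}) gives a \emph{weak solution}.
Then the theorem of De Giorgi, Carriero and Leaci \cite{DCL} shows that $S_u$ is closed up to
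a negligible set, which gives a \emph{strong solution}.

In metric spaces with a doubling measure and a Poincar\'e inequality, the $\SBV$ class was
introduced by Ambrosio, Miranda and Pallara \cite{AMP}. They proved the compactness theorem, and
carried out the first step for a class of spaces that they call \emph{local}.
Lahti \cite{L} showed that every $\BV$ function is a strict and uniform limit of $\SBV$
functions with essentially no new jumps. Thus many minimization problems can be moved from
$\BV$ to $\SBV$ without changing the infimum. The remaining passage, from $\SBV$ to
closed discontinuity sets, is the subject of this paper. We show that it can always be made
at the level of infima, and we find the sharp condition on the space under which
the De Giorgi--Carriero--Leaci theory holds.

Let $(X,d,\mu)$ be such a space, let $\Om\subset X$ be bounded and open, and let
$f\in L^\infty(\Om)$ and $1<p<\infty$. Weak solutions are the minimizers in $\SBV^p(\Om)$ of
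\[
\MS(u):=\int_\Om g_u^p\,d\mu+\Sigma_u(\Om)+\int_\Om|u-f|^p\,d\mu .
\]
Here $g_u$ is the length of the approximate gradient, and $\Sigma_u$ is a surface measure on $S_u$
comparable to the codimension one Hausdorff measure $\HH$; definitions are given in
Section \ref{sec:prelim}. In $\R^n$ we have $\Sigma_u(\Om)=\HH^{n-1}(S_u)$.
Strong solutions are the minimizers of
\[
\MS(v,K):=\MS(v)+\HH(K\setminus S_v)
\]
over relatively closed sets $K\subset\Om$ with $\HH(K)<\infty$ and bounded Sobolev functions
$v\in N^{1,p}(\Om\setminus K)$. We denote by $K_u$ the support in $\Om$ of the measure $\HH|_{S_u}$.

We say that $X$ satisfies $(H_\alpha)$ if there are $C_H,R>0$ such that
\[
\osc_{B(x,s)}h\le C_H\Big(\frac sr\Big)^\alpha\osc_{B(x,r)}h
\]
whenever $0<s\le r\le R$ and $h$ is $p$-harmonic in $B(x,r)$. This always holds for some small
$\alpha>0$, see \cite{KS}. By the \emph{quadratic case} we mean that $p=2$ and that
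$g_u$ obeys the parallelogram law.

\begin{theorem}\label{thm:main}
Let $X,\Om,f$ and $p$ be as above.
\begin{itemize}
\item A weak solution exists, and $\min\MS(u)=\inf\MS(v,K)$.
\item If $X$ satisfies $(H_\alpha)$ for some $\alpha>1-1/p$, then for every weak solution $u$
we have $\HH(K_u\triangle S_u)=0$, and $(u,K_u)$ is a strong solution.
\item In the quadratic case, the same conclusion holds under $(H_{1/2})$.
\end{itemize}
\end{theorem}

For $p=2$ this gives strong solutions in every Carnot group and every compact $\RCD(K,N)$ space;
see Corollary \ref{cor:examples}. The closedness of the jump set comes from one of the density estimates
\begin{align}
\HH(S_u\cap B(x,r))&\ge c\,\frac{\mu(B(x,r))}{r},\tag{D}\label{eq:D}\\
\int_{B(x,r)}g_u^p\,d\mu+\HH(S_u\cap B(x,r))&\ge c\,\frac{\mu(B(x,r))}{r}.\tag{E}\label{eq:E}
\end{align}
We say that $X$ satisfies \eqref{eq:D}, or \eqref{eq:E}, if there is $R>0$, and for every $\Lambda\ge1$
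a constant $c>0$, such that the estimate holds whenever $r\le R$, $u$ is a
$(\Lambda,0)$-quasiminimizer in $B(x,r)$ (Definition \ref{def:quasi}), and $x\in K_u$.
Our H\"older conditions are exactly what these estimates require.

\begin{theorem}\label{thm:equivalence}
The space $X$ satisfies \eqref{eq:D} if and only if it satisfies $(H_\alpha)$ for some
$\alpha>1-1/p$. If it satisfies \eqref{eq:E}, then it satisfies $(H_{1-1/p})$,
and in the quadratic case the converse holds.
\end{theorem}

Below the critical exponent, not only the estimates but existence itself can fail.
This happens already for the functional \eqref{eq:classical} in the Euclidean plane.

\begin{theorem}\label{thm:plane}
Let $n=2$ and $L\ge1$.
\begin{itemize}
\item If $L\le3+2\sqrt2$, then \eqref{eq:classical} has a minimizer for every measurable
$w\colon\R^2\to[1,L]$, every bounded open $\Om$, and every $f\in L^\infty(\Om)$.
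\item If $L>3+2\sqrt2$, there is a measurable $w\colon\R^2\to\{1,L\}$ such that
\eqref{eq:classical} has no minimizer whenever $\Om\neq\emptyset$ is bounded and open and
$f\in L^\infty(\Om)$ is not constant on any disk. For the same data, $\MS$ has no strong solution
in the space $(\R^2,w\,dx)$, and the jump set of every weak solution is dense in $\Om$.
\end{itemize}
\end{theorem}

In Euclidean spaces the theorem of \cite{DCL} has been extended in many directions,
see e.g. \cite{FF} for anisotropic energies and \cite{BL,D} for almost minimizers and quasiminimizers.
The usual proofs exploit the fact that the normalized energy $r^{1-n}\int_{B(x,r)}|\nabla h|^2$ of a
harmonic function decays as $r\to0$. Our proof for $\alpha>1-1/p$ follows this scheme,
with a Lipschitz truncation in place of the blow-up argument. The significance of the exponent $1/2$
is familiar from fracture mechanics: Chambolle, Giacomini and Ponsiglione \cite{CGP} showed in the plane
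that it separates the singularities that create short cracks from those that do not.

At the critical exponent the normalized energy need not decay, and a different argument is required.
We subtract from $u$ a new harmonic function at each scale, and prove decay for the remainder.
This works because a function with a small jump set can be made into a Sobolev function by changing
it on a set of small codimension one content (Proposition \ref{prop:fill}), and under $(H_{1/2})$
harmonic functions have little energy on such sets (Lemma \ref{lem:cross}).

The first claim of Theorem \ref{thm:main} is proved in Section \ref{sec:weak},
the density estimates in Section \ref{sec:density}, their converse in Section \ref{sec:converse},
and Theorem \ref{thm:plane} in Section \ref{sec:examples}.

\section{Preliminaries}\label{sec:prelim}

Here we fix the notation and collect the background results. General references are \cite{BB,HKST}
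for upper gradients and the Newton--Sobolev spaces $N^{1,p}$, and \cite{A,AMP,M} for $\BV$ functions.

The space $(X,d,\mu)$ is complete and has more than one point. The measure $\mu$ is doubling, and
a $(1,1)$-Poincar\'e inequality holds with dilation $\lambda\ge1$. We fix $1<p<\infty$ and
$\sigma:=1000\lambda$. Constants $C,c>0$ depend only on $p$ and the constants of the space,
unless we say otherwise. The letter $\Om$ stands for a bounded open set. For a ball $B=B(x,r)$ we write
$tB:=B(x,tr)$ and
\[
\omega(B):=\mu(B)/r .
\]
By doubling, there is $Q\ge1$ such that
\begin{equation}\label{eq:Q}
\omega(B(y,s))\ge c\,(s/r)^Q\,\omega(B(x,r))\qquad\text{for }y\in B(x,r),\ 0<s\le r.
\end{equation}
The measure $\HH(A)$ is the limit as $R\to0$ of the infimum of $\sum_k\omega(B_k)$ over coverings of
$A$ by balls of radius at most $R$. Sets of finite $\HH$-measure are $\mu$-negligible.
We use two standard density facts. If $\nu$ is a finite Borel measure and $A$ is a Borel set, then
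\begin{equation}\label{eq:dens1}
\limsup_{r\to0}\frac{\nu(B(x,r))}{\omega(B(x,r))}>t\ \text{ for all }x\in A
\quad\Longrightarrow\quad t\HH(A)\le C\nu(A).
\end{equation}
If $\HH(A)<\infty$, then
\begin{equation}\label{eq:dens2}
\limsup_{r\to0}\frac{\HH(A\cap B(x,r))}{\omega(B(x,r))}>0\quad\text{for $\HH$-a.e. }x\in A.
\end{equation}

Let $u\in\BV(\Om)$, with variation measure $\|Du\|$, lower and upper approximate limits
$u^\wedge$ and $u^\vee$, and jump set $S_u:=\{u^\wedge<u^\vee\}$. The coarea formula states that
$\|Du\|(A)=\int_\R P(\{u>t\},A)\,dt$ for Borel sets $A$. The perimeter $P(E,\cdot)$ of a set of finite
perimeter is comparable to $\HH$ restricted to the measure-theoretic boundary $\partial^*E$.
By \cite[Theorem 5.3]{AMP}, $\|Du\|$ is the sum of an absolutely continuous part, a Cantor part
that vanishes on sets of $\sigma$-finite $\HH$-measure, and the jump part $\|Du\||_{S_u}$.
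The last one is comparable to $(u^\vee-u^\wedge)\HH|_{S_u}$.
If there is no Cantor part, then $u\in\SBV(\Om)$.

For $u\in N^{1,p}_{\loc}$ we denote by $g_u$ the minimal $p$-weak upper gradient. We extend this to
$u\in\BV(\Om)$ as follows. By the Poincar\'e inequality and the usual maximal function estimate,
almost all of $\Om$ is covered by Borel sets $A_k$ on which $u$ agrees with Lipschitz
functions $\ell_k$. Let $g_u:=g_{\ell_k}$ on $A_k$. By locality \cite[Corollary 2.21]{BB},
this is well defined and consistent with the Sobolev case. Moreover, $g_u=g_v$ a.e. on $\{u=v\}$, and
$g_{su+tv}\le|s|g_u+|t|g_v$. The density points of $A_k$ belong to none of the sets
$\partial^*\{u-\ell_k>t\}$, so $\|D(u-\ell_k)\|$ does not charge them. Hence
\begin{equation}\label{eq:diffuse}
\|Du\|(A\setminus S_u)\le\int_Ag_u\,d\mu\qquad\text{for }u\in\SBV(\Om).
\end{equation}
In the quadratic case, $\langle u,v\rangle:=\frac14(g_{u+v}^2-g_{u-v}^2)$ is bilinear and
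$|\langle u,v\rangle|\le g_ug_v$ a.e.

We denote by $\SBV^p(\Om)$ the vector space of \emph{bounded} functions $u\in\SBV(\Om)$ with
$g_u\in L^p(\Om)$ and $\HH(S_u)<\infty$. For balls $B\subset\Om$ we define
\[
e(u,B):=\frac1{\omega(B)}\int_Bg_u^p\,d\mu,\qquad j(u,B):=\frac{\HH(S_u\cap B)}{\omega(B)},
\qquad F(u,B):=e(u,B)+j(u,B).
\]

For $a<b$ let $T_{a,b}u:=\min\{b,\max\{a,u\}\}$. The surface measure of $u\in\BV(\Om)$ is defined by
\[
\Sigma_u(A):=\sup\sum_k\frac{\|DT_{a_k,b_k}u\|(A_k)}{b_k-a_k},
\]
where the supremum is over finite families of disjoint Borel sets $A_k\subset A\cap S_u$ and
numbers $a_k<b_k$. This is a Borel measure, and truncating $u$ does not increase it.
It equals $P(E,\cdot)$ when $u=\chi_E$, and $\HH^{n-1}|_{S_u}$ when $X=\R^n$.
The set $S_u$ is the union of the sets $\{u^\wedge\le a<b\le u^\vee\}$ with $a,b$ rational, so the
description of the jump part gives
\begin{equation}\label{eq:Sigma}
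C^{-1}\HH|_{S_u}\le\Sigma_u\le C\,\HH|_{S_u}.
\end{equation}

The first lemma shows that $\MS(v,K)$ is well defined; compare \cite[Section 5]{L}.

\begin{lemma}\label{lem:closed}
Let $K\subset\Om$ be relatively closed with $\HH(K)<\infty$, and let $v\in N^{1,p}(\Om\setminus K)$
be bounded. Then $v\in\SBV^p(\Om)$ and $\HH(S_v\setminus K)=0$.
\end{lemma}

\begin{proof}
Cover $K$ by balls $B_k$ of radii $r_k\le1/i$ with $\sum_k\omega(B_k)\le\HH(K)+1$, and let
$\eta_i:=\sup_k(1-\dist(\cdot,B_k)/r_k)_+$. Then $\eta_i\to0$ in $L^1(X)$, and $\eta_i$ has an
upper gradient with integral at most $C(\HH(K)+1)$. Thus the functions $(1-\eta_i)v$ are bounded in
$N^{1,1}(\Om)$ and converge to $v$ in $L^1(\Om)$. So $v\in\BV(\Om)$.
The singular part of $\|Dv\|$ is carried by $K$, which gives the remaining claims.
\end{proof}

The second lemma allows us to glue functions along spheres.

\begin{lemma}\label{lem:cut}
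Let $B=B(x,r)$ with $2B\subset\Om$, and let $A$ be a Borel set. Then there is $\rho\in(r,3r/2)$ such that
the sphere $\Gamma:=\{d(x,\cdot)=\rho\}$ satisfies
\[
\HH(\Gamma)\le C\omega(B),\qquad\HH(\Gamma\cap A)\le C\mu(A)/r,
\]
and such that $u\chi_{B(x,\rho)}\in\SBV^p(\Om)$ for all $u\in\SBV^p(\Om)$.
\end{lemma}

\begin{proof}
Cover $A$ by balls $B_k$ of radii $r_k<\delta$ with $\sum_k\mu(B_k)\le C\mu(A)+\delta$.
Sum $\omega(B_k)$ over those $B_k$ that meet the sphere of radius $\rho$. This sum has integral at most
$2\sum_k\mu(B_k)$ with respect to $\rho$. Let $\delta\to0$ and use Fatou's lemma, and do the same
with $2B$ in place of $A$. We get both estimates for a set of radii of positive measure.
By coarea, we can also require $E:=B(x,\rho)$ to have finite perimeter. Then
$\|D(u\chi_E)\|\le\|Du\|+\|u\|_\infty P(E,\cdot)$, and the last claim follows.
\end{proof}

A function is $p$-harmonic in an open set if it is continuous, belongs to $N^{1,p}_{\loc}$, and minimizes
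$\int g_h^p\,d\mu$ under compactly supported perturbations. We only consider such functions
in balls of radius less than $\frac13\diam X$. For such a ball $B$ and a bounded Lipschitz function $\ell$,
there is a bounded $h$ that minimizes $\int_Bg_h^p\,d\mu$ subject to $h-\ell\in N_0^{1,p}(B)$,
and $h$ is $p$-harmonic in $B$. If $h$ is $p$-harmonic in $2B$, respectively $\sigma B$, then
\[
e(h,B)\le Cr^{1-p}\big(\osc_{2B}h\big)^p,\qquad\big(\osc_Bh\big)^p\le Cr^{p-1}e(h,\sigma B).
\]
For these facts see \cite{KS} and \cite[Chapters 7 and 8]{BB}. It follows that $(H_\alpha)$ is
equivalent to
\begin{equation}\label{eq:Henergy}
e(h,\tau B)\le C\tau^\beta e(h,B),\qquad0<\tau\le1,\qquad\beta:=p\alpha-p+1,
\end{equation}
for all $p$-harmonic functions in sufficiently small balls $B$.
Finally, $g_h^p$ satisfies a reverse H\"older inequality by Gehring's lemma (see \cite{MZ}), and
$\mu(\tau B)/\mu(B)$ decays like a power of $\tau$ by \cite[Corollary 3.8]{BB}.
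Hence in every space there is $\gamma>0$ such that
\begin{equation}\label{eq:gehring}
\int_{\tau B}g_h^p\,d\mu\le C\tau^\gamma\int_{\sigma B}g_h^p\,d\mu,\qquad0<\tau\le1,
\end{equation}
whenever $h$ is $p$-harmonic in $\sigma B$.

\section{Functions with small jump sets}\label{sec:fill}

In this section we prove our main tool. Euclidean results of this type, for the symmetric gradient,
can be found in \cite{CCS,CFI}. We write $m(B)$ for a median of $u$ on the ball $B$.

\begin{lemma}\label{lem:median}
There is $\eps_0>0$ such that the following holds. Let $B=B(x,r)$ and $u\in\SBV^p(\lambda B)$ with
$j(u,\lambda B)\le\eps_0$. Then for every ball $B'\subset B$ of radius at least $r/50$,
\[
|m(B')-m(B)|\le Cr\fint_{\lambda B}g_u\,d\mu .
\]
\end{lemma}

\begin{proof}
For a.e. $t>m(B)$, the Poincar\'e inequality gives
\[
\mu(B\cap\{u>t\})\le CrP(\{u>t\},\lambda B)
\le Cr\big(\HH(S_u\cap\lambda B)+P(\{u>t\},\lambda B\setminus S_u)\big).
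\]
Average over $t\in(m(B),m(B)+T)$, use coarea and \eqref{eq:diffuse}, and argue similarly below the median.
This gives, for every $T>0$,
\[
\frac{\mu(B\cap\{|u-m(B)|>T\})}{\mu(B)}\le C\eps_0+\frac{Cr}T\fint_{\lambda B}g_u\,d\mu .
\]
If $\eps_0$ is small and $T$ exceeds a large multiple of $r\fint_{\lambda B}g_u\,d\mu$, the right-hand
side is less than $\mu(B')/(2\mu(B))$. Then $|m(B')-m(B)|\le T$.
\end{proof}

\begin{proposition}\label{prop:fill}
There is $0<\eps_1<1$ such that the following holds. Let $B=B(x_0,r)$ and $u\in\SBV^p(\sigma B)$ with
$j:=j(u,\sigma B)\le\eps_1$, and let $G$ be the Hardy--Littlewood maximal function of
$g_u\chi_{\sigma B}$. Then there is an open set $U$ with the following properties.
\begin{enumerate}
\item[(a)] We have $\mu(U)\le Cj^{1+1/Q}\mu(B)$, and $U$ is covered by balls $D_k$ of radius at most $r/10$
that meet $S_u$ and satisfy $\sum_k\omega(D_k)\le C\HH(S_u\cap\sigma B)$.
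\item[(b)] There is $\tilde u\in N^{1,p}(2B)$ with $\tilde u=u$ a.e. in $2B\setminus U$ and
$\int_{2B}g_{\tilde u}^p\,d\mu\le C\int_{\sigma B}g_u^p\,d\mu$.
\item[(c)] For every $t>0$ there is a $Ct$-Lipschitz function $\ell$ on $X$ with $|\ell|\le\|u\|_\infty$ and
\[
\mu(2B\cap\{\ell\ne u\})\le\mu(\{G>t\})+Cj^{1+1/Q}\mu(B).
\]
\end{enumerate}
If $j=0$, then $U=\emptyset$.
\end{proposition}

\begin{proof}
Let $\nu:=\HH|_{S_u\cap\sigma B}$, and let $U$ be the union of all balls $D$ of radius at most
$\sigma r$ with $\nu(D)>\eps_0\omega(D)$. Such a ball is centered in $2\sigma B$, so by \eqref{eq:Q}
its radius is at most $Cj^{1/Q}r$. For small $\eps_1$, the $5$-covering lemma now gives (a).
It also follows, for small $\eps_1$, that $\delta(x):=\dist(x,X\setminus U)<r$ for $x\in2B$.

Let $x\in2B$ and $\delta(x)<s\le20r$. Then $B(x,\lambda s)\not\subset U$, so
$j(u,B(x,\lambda s))\le\eps_0$. By Lemma \ref{lem:median},
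\begin{equation}\label{eq:med}
|m(B')-m(B(x,s))|\le CsG(x)\quad\text{for all balls $B'\subset B(x,s)$ of radius at least $s/50$.}
\end{equation}
Take a Whitney covering of $U$ by balls $B_i=B(x_i,r_i)$ with $r_i=\delta(x_i)/10$, such that the balls
$2B_i$ have bounded overlap. Take a partition of unity by $C/r_i$-Lipschitz functions $\phi_i$ vanishing
outside $2B_i$. In $2B$, let $\tilde u:=u$ outside $U$ and $\tilde u:=\sum_i\phi_i\,m(B_i)$ in $U$.

If $x\in2B\cap U$ and $2B_i$ meets $B(x,\delta(x)/2)$, then $r_i\ge\delta(x)/24$ and
$B_i\subset B(x,2\delta(x))$. Thus \eqref{eq:med} gives
$|m(B_i)-m(B(x,2\delta(x)))|\le C\delta(x)G(x)$. It follows that
\begin{equation}\label{eq:near}
|\tilde u(x)-\tilde u(y)|\le Cd(x,y)G(x)\qquad\text{for }y\in2B\cap B(x,\delta(x)/2),
\end{equation}
and also that $|\tilde u(x)-m(B(x,2\delta(x)))|\le C\delta(x)G(x)$.
On the other hand, at a Lebesgue point $x\notin U$ we have $m(B(x,s))\to\tilde u(x)$ as $s\to0$.
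In both cases, summing \eqref{eq:med} over dyadic radii gives
\[
|\tilde u(x)-m(B(x,s))|\le CsG(x)\qquad\text{for }2\delta(x)\le s\le20r,\ s>0.
\]
If $d(x,y)\ge\frac12\max\{\delta(x),\delta(y)\}$, we apply this to the balls
$B(y,4d(x,y))\subset B(x,5d(x,y))$ and use \eqref{eq:med} once more. Otherwise we use \eqref{eq:near}.
We conclude that for $x,y\in2B$ outside a null set,
\[
|\tilde u(x)-\tilde u(y)|\le Cd(x,y)(G(x)+G(y)).
\]
The maximal theorem and the embedding of the Haj\l asz space into $N^{1,p}$ (see \cite[Chapter 10]{HKST})
now give (b). For (c), take a truncated McShane extension of $u$ from
the set $\{G\le t\}\cap2B\setminus U$, with a null set removed.
\end{proof}

\section{Weak solutions and the approximation result}\label{sec:weak}

In this section no H\"older condition is assumed. The closure statement in the next proposition
is from \cite{AMP}. We include its proof, since it comes together with the lower semicontinuity of $\Sigma_u$.

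\begin{proposition}\label{prop:compact}
Let $(u_i)\subset\SBV^p(\Om)$ with
$\sup_i\big(\|u_i\|_\infty+\int_\Om g_{u_i}^p\,d\mu+\HH(S_{u_i})\big)<\infty$. Then a subsequence converges in
$L^1(\Om)$ to some $u\in\SBV^p(\Om)$, and along it, for every open $V\subset\Om$,
\[
\Sigma_u(V)\le\liminf_{i\to\infty}\Sigma_{u_i}(V),\qquad
\int_Vg_u^p\,d\mu\le\liminf_{i\to\infty}\int_Vg_{u_i}^p\,d\mu .
\]
\end{proposition}

\begin{proof}
By compactness in $\BV$ (see \cite{M}), we can assume that $u_i\to u\in\BV(\Om)$ in $L^1(\Om)$.
By \eqref{eq:diffuse} and H\"older's inequality, for every open $W\subset\Om$ we have
\[
\|DT_{a,b}u\|(W)\le(b-a)\liminf_{i\to\infty}\Sigma_{u_i}(W)+\mu(W)^{1-1/p}\sup_i\|g_{u_i}\|_{L^p(\Om)}.
\]
Finitely many disjoint compact $\mu$-null sets have disjoint neighborhoods of arbitrarily small measure.
Thus, by inner regularity, for disjoint $\mu$-null Borel sets $A_k\subset V$ we have
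\begin{equation}\label{eq:lsc}
\sum_k\frac{\|DT_{a_k,b_k}u\|(A_k)}{b_k-a_k}\le\liminf_{i\to\infty}\Sigma_{u_i}(V).
\end{equation}
This proves the first inequality, and hence $\HH(S_u)<\infty$.
Let $N\subset\Om\setminus S_u$ be a $\mu$-null Borel set, and let
$A_k:=N\cap\{k\delta\le u^\vee<(k+1)\delta\}$. We have $u^\vee=t$ on $\partial^*\{u>t\}\setminus S_u$,
so coarea gives $\|DT_{k\delta,(k+1)\delta}u\|(A_k)=\|Du\|(A_k)$. By \eqref{eq:lsc},
$\|Du\|(N)\le\delta\sup_i\Sigma_{u_i}(\Om)$ for every $\delta>0$. Thus $u\in\SBV(\Om)$.

We can assume that $g_{u_i}\to g$ weakly in $L^p(\Om)$, and that the measures
$g_{u_i}^p\mu+\HH|_{S_{u_i}}$ converge weakly* to a finite measure $\nu$. It remains to show that
$g_u\le g$ a.e. For a.e. $x$ there is $0<A<\infty$ such that $\nu(2\sigma B)\le A\mu(B)$ for all small balls
$B=B(x,r)$. Then $j(u_i,\sigma B)\le CAr\le\eps_1$ for small $r$ and large $i$. Fix $t\ge1$.
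Proposition \ref{prop:fill}(c) gives $Ct$-Lipschitz functions $\ell_i$ such that
$\chi_i:=\chi_{\{\ell_i\ne u_i\}}$ satisfies $\fint_B\chi_i\,d\mu\le CA(t^{-p}+r)$.
For a subsequence, $\ell_i\to\ell$ uniformly in $B$ and $\chi_i\to\chi$ weakly in $L^p(B)$.
Since $g_{\ell_i}\le g_{u_i}+Ct\chi_i$, the lemmas of Mazur and Fuglede give $g_\ell\le g+Ct\chi$.
Since $(u_i-\ell_i)(1-\chi_i)=0$, we have $u=\ell$, and hence $g_u=g_\ell$, a.e. on $\{\chi<1\}$. Therefore
\[
\fint_B\min\{1,(g_u-g)_+\}\,d\mu\le Ct\fint_B\chi\,d\mu\le CA(t^{1-p}+tr).
\]
At a Lebesgue point of the integrand, we let $r\to0$ and then $t\to\infty$.
\end{proof}

In Euclidean spaces, results of the following kind are proved in \cite{BCP,CT,dPFP}.
The classical route to them uses the De Giorgi--Carriero--Leaci theorem. By Theorem \ref{thm:plane},
this route is not available to us.

\begin{theorem}\label{thm:approx}
Let $u\in\SBV^p(\Om)$ and $\eps>0$. Then there are a relatively closed set $K\subset\Om$ and a function
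$v\in\SBV^p(\Om)$, locally Lipschitz in $\Om\setminus K$, such that $\|v\|_\infty\le\|u\|_\infty$ and
\begin{itemize}
\item $\mu(\{u\ne v\})<\eps$, $\ \int_\Om g_{u-v}^p\,d\mu<\eps$, and $\|D(u-v)\|(\Om)<\eps$,
\item $\HH(K\triangle S_u)<\eps$ and $\Sigma_v(\Om)+\HH(K\setminus S_v)<\Sigma_u(\Om)+\eps$.
\end{itemize}
\end{theorem}

\begin{proof}
Fix $0<\delta<1$. Take a compact set $K_0\subset S_u$ with $\HH(S_u\setminus K_0)<\delta$, and let
$W:=\Om\setminus K_0$. Take a Whitney covering of $W$ by balls $B_i=B(x_i,r_i)$ with
\[
r_i=\min\{\delta,\dist(x_i,X\setminus W)\}/(10\sigma),
\]
such that the balls $\sigma B_i$ have bounded overlap and are locally finite in $W$.
Take a partition of unity by $C/r_i$-Lipschitz functions $\phi_i$ vanishing outside $B_i$. Let
\[
q_i:=\int_{\sigma B_i\cap\{2g_u>\delta^{-1/p}\}}g_u^p\,d\mu+\HH(S_u\cap\sigma B_i).
\]
Then $q:=\sum_iq_i\to0$ as $\delta\to0$. Call $i$ good if $q_i\le\eps_2\,\omega(B_i)$, where $\eps_2>0$
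is a small constant, and bad otherwise.

For good $i$, apply Proposition \ref{prop:fill}(c) in $B_i$ with $t_i:=r_i^{-1/p}$. By the weak type
estimate for the maximal function, we get a $Ct_i$-Lipschitz function $\ell_i$ such that
$Z_i:=2B_i\cap\{\ell_i\ne u\}$ satisfies $\mu(Z_i)\le Cr_iq_i\le C\eps_2\mu(B_i)$.
If $i,k$ are good and $B_i$ meets $B_k$, then for small $\eps_2$ the functions $\ell_i$ and $\ell_k$ agree
at some point of $2B_i\cap2B_k$. Thus
\begin{equation}\label{eq:neighbors}
|\ell_i-\ell_k|\le Ct_ir_i\qquad\text{in }B_i.
\end{equation}
For bad $i$, let $Z_i:=2B_i$, so that again $\mu(Z_i)\le Cr_iq_i$. Lemma \ref{lem:cut} gives a concentric
ball $D_i$, with $B_i\subset D_i\subset2B_i$, whose sphere $\Gamma_i$ satisfies $\HH(\Gamma_i)\le Cq_i$. Define
\[
D:=\bigcup_{i\text{ bad}}D_i,\qquad K:=K_0\cup\bigcup_{i\text{ bad}}\Gamma_i,\qquad
v:=\chi_{W\setminus D}\sum_{i\text{ good}}\phi_i\ell_i .
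\]
Then $K$ is relatively closed, $\HH(K\setminus K_0)\le Cq$, and $v$ is locally Lipschitz in
$\Om\setminus K$. By \eqref{eq:neighbors}, $g_v\le Ct_i$ a.e. in $B_i\setminus D$.
Let $Z:=W\cap\{u\ne v\}$. Each point of $Z\setminus D$ lies in $Z_i\cap B_i$ for some good $i$. Hence
\[
\mu(Z)+\int_Zg_v^p\,d\mu\le C\sum_i\frac{\mu(Z_i)}{r_i}\le Cq .
\]
By Lemma \ref{lem:closed}, $v\in\SBV^p(\Om)$ and $\HH(S_v\setminus K)=0$. Moreover,
$\int_\Om g_{u-v}^p\,d\mu\le C\int_Z(g_u^p+g_v^p)\,d\mu\to0$ as $\delta\to0$.

The finite measure $\nu:=\sum_ir_i^{-1}\mu|_{Z_i}$ does not charge $K_0$. If $x\in K_0$ and $Z_i$ meets
$B(x,s)$, then $r_i\le s$. So $\mu(Z\cap B(x,s))\le s\,\nu(B(x,s))$, and by \eqref{eq:dens1},
$Z$ has density zero at $\HH$-a.e. point of $K_0$. It follows that $\HH(K_0\setminus S_v)=0$ and
$\HH(S_{u-v})\le\delta+Cq$. By coarea it also follows that $\|D(T_{a,b}u-T_{a,b}v)\|(K_0)=0$ for all $a<b$,
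and so $\Sigma_v(K_0)\le\Sigma_u(K_0)$. All the claims now hold for small $\delta$.
\end{proof}

Truncation at the levels $\pm\|f\|_\infty$ decreases $\MS$. Thus Proposition \ref{prop:compact} gives a
weak solution, and every weak solution satisfies $|u|\le\|f\|_\infty$. Lemma \ref{lem:closed} and
Theorem \ref{thm:approx} show that $\min\MS(u)=\inf\MS(v,K)$. This proves the first claim of
Theorem \ref{thm:main}.

\section{Density estimates}\label{sec:density}

In this section we prove the rest of Theorem \ref{thm:main}. We use the following broad version of
the notion of quasiminimality in \cite{D}.

\begin{definition}\label{def:quasi}
Let $\Lambda\ge1$ and $\kappa\ge0$. We say that $u\in\SBV^p(\Om)$ is a
$(\Lambda,\kappa)$-\emph{quasiminimizer} in $\Om$ if
\[
\int_Dg_u^p\,d\mu+\Lambda^{-1}\HH(S_u\cap D)\le\int_Dg_v^p\,d\mu+\Lambda\HH(S_v\cap D)+\kappa\mu(D)
\]
for every closed ball $D\subset\Om$ and every $v\in\SBV^p(\Om)$ with $v=u$ outside $D$.
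\end{definition}

By \eqref{eq:Sigma} and truncation of $v$, weak solutions are $(C,2^p\|f\|_\infty^p)$-quasiminimizers.
Taking $v:=u\chi_{X\setminus B(x,\rho)}$ with $\rho$ from Lemma \ref{lem:cut}, we see that
quasiminimizers satisfy
\begin{equation}\label{eq:upper}
F(u,B(x,r))\le C\Lambda(\Lambda+\kappa r)\qquad\text{whenever }B(x,2r)\subset\Om .
\end{equation}

The next lemma constructs a competitor. It is stated for an arbitrary function $z$, because in the
critical case we will not apply it to $u$ itself.

\begin{lemma}\label{lem:competitor}
For every $0<\eta<1$ there is $\eps>0$ such that the following holds. Let $B=B(x,r)$ with
$r<\frac13\diam X$, let $z\in\SBV^p(\sigma B)$ with $j(z,\sigma B)\le\eps$, and let
$E:=F(z,\sigma B)\,\omega(B)$. Then there are a closed ball $D$ with $B\subset D\subset\frac32B$, and a function
$v\in\SBV^p(\sigma B)$ that equals $z$ outside $D$ and is $p$-harmonic in $B$, such that
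\[
\int_Dg_v^p\,d\mu\le CE,\qquad\HH(S_v\cap D)\le\eta E,\qquad
\int_B(g_z^p-2^pg_v^p)_+\,d\mu\le C\Delta,
\]
where $\Delta:=\int_D(g_z^p-g_v^p)\,d\mu+\eta E\ge0$. In the quadratic case, also
$\int_Bg_{z-v}^2\,d\mu\le C\Delta$.
\end{lemma}

\begin{proof}
Let $G$ be the maximal function of $g_z\chi_{\sigma B}$, and let $t_k:=2^kr^{-1/p}$. We have
\[
\sum_{k=1}^\infty t_k^p\,\mu(\{G>t_k\})\le C\int_XG^p\,d\mu\le CE .
\]
So for any $N$, some $t\in\{t_1,\ldots,t_N\}$ satisfies $t^p\mu(\{G>t\})\le CE/N$.
Let $\ell$ be given by Proposition \ref{prop:fill}(c), and let $Z:=2B\cap\{\ell\ne z\}$. Then
\[
\int_Zg_\ell^p\,d\mu+\frac{\mu(Z)}r\le Ct^p\mu(Z)\le C\big(N^{-1}+2^{Np}\eps^{1/Q}\big)E .
\]
Let $A$ be the set of points of $2B$ at which $Z$ does not have density zero, so that $\mu(A)=\mu(Z)$.
Take $\rho$ and $\Gamma$ from Lemma \ref{lem:cut}. Choosing $N$ large and then $\eps$ small, we get
\[
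\int_Zg_\ell^p\,d\mu\le\eta E/2\qquad\text{and}\qquad\HH(\Gamma\cap A)\le\eta E .
\]
Let $h$ be the $p$-harmonic replacement of $\ell$ in $B$, with $h=\ell$ outside $B$.
Let $v:=h$ in $B(x,\rho)$ and $v:=z$ elsewhere, and let $D:=B(x,\rho)\cup\Gamma$.
At the points of $\Gamma\setminus A$, the function $v$ agrees with the continuous function $\ell$
outside a set of density zero. Hence $\HH(S_v\cap D)\le\eta E$.

Let $\Theta:=\int_B(g_\ell^p-g_h^p)\,d\mu\ge0$. Since $g_z=g_\ell$ a.e. in $D\setminus Z$, we have
$\int_Dg_v^p\,d\mu=\int_Dg_\ell^p\,d\mu-\Theta\le CE$ and
\begin{equation}\label{eq:gain}
\Theta+\int_{Z\cap D}(g_z^p+g_\ell^p)\,d\mu
=\int_D(g_z^p-g_v^p)\,d\mu+2\int_{Z\cap D}g_\ell^p\,d\mu\le\Delta .
\end{equation}
By strict convexity and homogeneity, for $a,b\ge0$ we have
\[
(a^p-2^pb^p)_+\le C\Big(\frac{a^p+b^p}2-\Big(\frac{a+b}2\Big)^p\Big).
\]
Comparing $h$ with $(\ell+h)/2$ gives $\int_B((g_\ell+g_h)/2)^p\,d\mu\ge\int_Bg_h^p\,d\mu$.
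Thus $\int_B(g_\ell^p-2^pg_h^p)_+\,d\mu\le C\Theta$. In the quadratic case,
$\int_Bg_{\ell-h}^2\,d\mu=\Theta$ by orthogonality. Together with \eqref{eq:gain}, these facts give the
last two estimates.
\end{proof}

In the rest of this section, constants may also depend on $\Lambda$ and on the constants in $(H_\alpha)$.
All balls are assumed to be so small that \eqref{eq:Henergy} applies.
A harmonic function is orthogonal to compactly supported Sobolev functions. The key to the critical case is
that it is almost orthogonal also to functions with jumps.

\begin{lemma}\label{lem:cross}
In the quadratic case, assume $(H_{1/2})$. Let $h$ be $2$-harmonic in $\sigma B$ with finite energy.
Let $\zeta\in\SBV^2(\sigma B)$ vanish outside $\frac32B$, and suppose that
$\HH(S_\zeta)\le\eps_1\omega(B)/(2\sigma)$. Then
\[
\Big|\int_{\sigma B}\langle h,\zeta\rangle\,d\mu\Big|
\le Ce(h,\sigma B)^{1/2}\Big(\int_{\sigma B}g_\zeta^2\,d\mu+\HH(S_\zeta)\Big).
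\]
\end{lemma}

\begin{proof}
Let $r$ be the radius of $B$. Extend $\zeta$ by zero and apply Proposition \ref{prop:fill}
with $2B$ in place of $B$. The balls $D_k$ have radius at most $r/5$ and meet $S_\zeta$, so they lie in $2B$.
Thus $\tilde\zeta$ vanishes outside $2B$, and $\int\langle h,\tilde\zeta\rangle\,d\mu=0$. It follows that
\[
\Big|\int_{\sigma B}\langle h,\zeta\rangle\,d\mu\Big|
=\Big|\int_U\langle h,\zeta-\tilde\zeta\rangle\,d\mu\Big|
\le C\|g_h\|_{L^2(U)}\|g_\zeta\|_{L^2(\sigma B)} .
\]
Apply \eqref{eq:Henergy}, with $\beta=0$, in the ball of radius $r$ concentric with $D_k$.
This gives $e(h,D_k)\le Ce(h,\sigma B)$, and so
\[
\int_Ug_h^2\,d\mu\le Ce(h,\sigma B)\sum_k\omega(D_k)\le Ce(h,\sigma B)\,\HH(S_\zeta).
\]
Young's inequality completes the proof.
\end{proof}

\begin{theorem}\label{thm:density}
Under either of the assumptions below there are $c,R>0$, with $R$ independent of $\Lambda$, such that the
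corresponding estimate holds whenever $u$ is a $(\Lambda,\kappa)$-quasiminimizer in $\Om$, $x\in K_u$,
$B(x,r)\subset\Om$, and $r\le R$.
\begin{enumerate}
\item[(i)] If $(H_\alpha)$ holds with $\alpha>1-1/p$, then $j(u,B(x,r))+\kappa r\ge c$.
\item[(ii)] If $(H_{1/2})$ holds in the quadratic case, then $F(u,B(x,r))+\kappa r\ge c$.
\end{enumerate}
\end{theorem}

\begin{proof}
We will show that if $B(y,2s)\subset\Om$ and the quantity in question is sufficiently small for the ball
$B(y,s)$, then
\begin{equation}\label{eq:goal}
j(u,B(y,t))\to0\qquad\text{as }t\to0 .
\end{equation}
This suffices. Indeed, if the asserted estimate fails with a small $c$, then \eqref{eq:goal} holds at every
$y\in B(x,r/4)$, by taking $s=r/4$. By \eqref{eq:dens2}, $\HH(S_u\cap B(x,r/4))=0$, contradicting $x\in K_u$.

(i) Let $B$ be a ball of radius $t$ with $\sigma B\subset\Om$ and $j(u,\sigma B)\le\eps$.
Apply Lemma \ref{lem:competitor} with $z=u$. Quasiminimality gives
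\[
\Delta+\HH(S_u\cap B)\le C\eta E+C\kappa\mu(B).
\]
By \eqref{eq:Henergy}, $e(v,\tau B)\le C\tau^\beta F(u,\sigma B)$ with $\beta>0$.
Using also \eqref{eq:Q}, we get
\[
F(u,\tau B)\le C\big(\tau^\beta+\tau^{-Q}\eta\big)F(u,\sigma B)+C\tau^{-Q}\kappa t .
\]
Choose $\tau$ and then $\eta$ so that the first coefficient is at most $1/2$. This fixes $\eps$.
Let $s_i:=(\tau/\sigma)^is$ and $\Phi_i:=F(u,B(y,s_i))+C'\kappa s_i$, with a large constant $C'$. Then
\[
\Phi_{i+1}\le\Phi_i/2\qquad\text{whenever }j(u,B(y,s_i))\le\eps .
\]
If $\kappa s\le1$, then $\Phi_0\le C$ by \eqref{eq:upper}. Fix $n$ with $2^{-n}C\le\eps$.
If $j(u,B(y,s))$ is small enough, then by \eqref{eq:Q} we have $j(u,B(y,s_i))\le\eps$ for all $i\le n$.
Hence $\Phi_n\le\eps$, and from then on the condition $j\le\eps$ holds automatically.
So $\Phi_i\to0$, which gives \eqref{eq:goal}.

(ii) We first prove the following claim, for a small $\eps>0$. Let $B$ have radius $t$, let
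$\sigma B\subset\Om$, and let $h$ be bounded and $2$-harmonic in $\sigma B$, with
\begin{equation}\label{eq:small}
e(h,\sigma B)\le\eps\qquad\text{and}\qquad F(u-h,\sigma B)\le\eps .
\end{equation}
Then there is a bounded $2$-harmonic function $v$ in $B$ such that
\begin{equation}\label{eq:step}
e(v,B)\le CF(u-h,\sigma B),\qquad F(u-h-v,B)\le\tfrac14F(u-h,\sigma B)+C\kappa t .
\end{equation}
Apply Lemma \ref{lem:competitor} to $z:=u-h$, and let $\zeta:=v-z$. Note that $S_z=S_u$ and
$S_{u+\zeta}=S_v$ in $\sigma B$, and that $\int g_\zeta^2\,d\mu+\HH(S_\zeta)\le CE\le C\eps\omega(B)$.
Since $u=h+z$ and $u+\zeta=h+v$, we have
\[
g_u^2-g_{u+\zeta}^2=g_z^2-g_v^2-2\langle h,\zeta\rangle .
\]
We compare $u$ with $u+\zeta$ and use Lemma \ref{lem:cross} for the last term. This gives
\[
\int_Bg_{z-v}^2\,d\mu+\HH(S_u\cap B)\le C\big(\Delta+\HH(S_u\cap B)\big)
\le C(\eta+\sqrt\eps)E+C\kappa\mu(B).
\]
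For small $\eta$ and $\eps$ we obtain \eqref{eq:step}.

Now let $B_i:=B(y,\sigma^{-i}s)$ and $\delta:=F(u,B_0)+\kappa s$. Start with $h_0:=0$.
Given $h_i$ in $B_i$ satisfying \eqref{eq:small}, let $v_i$ be the function in $B_{i+1}$ given by the claim,
and let $h_{i+1}:=h_i+v_i$. As long as this process continues, \eqref{eq:step} and the fact that $\sigma>4$ give
\[
F(u-h_i,B_i)\le C4^{-i}\delta\qquad\text{and}\qquad e(v_i,B_{i+1})\le C4^{-i}\delta .
\]
We apply \eqref{eq:Henergy} separately to each $v_k$ and find that
\[
e(h_i,B_i)^{1/2}\le\sum_{k<i}e(v_k,B_i)^{1/2}\le C\sum_{k<i}e(v_k,B_{k+1})^{1/2}\le C\delta^{1/2}.
\]
These constants do not depend on $i$. So if $\delta$ is small, \eqref{eq:small} holds at every step.
Then $j(u,B_i)\le F(u-h_i,B_i)\to0$, which gives \eqref{eq:goal}.
\end{proof}

\begin{corollary}\label{cor:closed}
Under either assumption of Theorem \ref{thm:density}, every quasiminimizer $u$ in $\Om$ satisfies
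$\HH(K_u\triangle S_u)=0$ and has a representative in $N^{1,p}(\Om\setminus K_u)$.
\end{corollary}

\begin{proof}
By definition, $\HH(S_u\setminus K_u)=0$. Let $\nu:=g_u^p\mu+\HH|_{S_u}$. By Theorem \ref{thm:density} and
\eqref{eq:dens1}, $\HH(A)\le C\nu(A)$ for Borel sets $A\subset K_u$. Thus $\HH(K_u)<\infty$ and
$\mu(K_u)=0$. It follows that $\HH(K_u\setminus S_u)\le C\nu(K_u\setminus S_u)=0$.
The last claim follows from Proposition \ref{prop:fill}(b) with $j=0$.
\end{proof}

For a weak solution $u$ we now have $\MS(u,K_u)=\MS(u)$. This completes the proof of Theorem \ref{thm:main}.

\section{Necessity of the H\"older condition}\label{sec:converse}

Theorem \ref{thm:density} with $\kappa=0$ gives the sufficiency claims of Theorem \ref{thm:equivalence}.
For the converse, we place a variable cost on jumps and use the resulting minimizers to test
a given $p$-harmonic function.

\begin{proof}[Proof of Theorem \ref{thm:equivalence}]
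Assume \eqref{eq:E}, which is weaker than \eqref{eq:D}. Let $B=B(x,r)$ be a small ball, and let $h$ be
$p$-harmonic in $\sigma B$ with $0<e_0:=e(h,\sigma B)<\infty$. Let $\mathcal A$ be the class of
$u\in\SBV^p(2B)$ with $u=h$ a.e. outside $B$. For a lower semicontinuous
$\theta\colon2B\to(0,\infty]$ with $\inf\theta>0$, let
\[
I_\theta(u):=\int_{2B}g_u^p\,d\mu+\int_{2B}\theta\,d\Sigma_u .
\]
The last term equals $\int_0^\infty\Sigma_u(\{\theta>t\})\,dt$. So by truncation,
Proposition \ref{prop:compact} and Fatou's lemma, $I_\theta$ has a minimizer $u$ in $\mathcal A$.
If $\theta$ is comparable to a number $t$ in some ball contained in $B$, then $t^{-1/p}u$ is a
$(\Lambda,0)$-quasiminimizer in that ball. Here $\Lambda$ depends only on the constant of comparison
and on the space. Define
\[
\theta_0(y):=\Big(\frac r{r-d(x,y)}\Big)^Q\quad\text{for }y\in B,\qquad
\theta_0:=\infty\quad\text{outside }B.
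\]

\emph{Step 1.} Let $T:=C_1e_0$ with a large constant $C_1$. We claim that
\begin{equation}\label{eq:stable}
\int_{2B}g_h^p\,d\mu\le I_{T\theta_0}(u)\qquad\text{for all }u\in\mathcal A .
\end{equation}
It is enough to consider a minimizer $u$. It satisfies $\HH(S_u\setminus B)=0$ and
$I_{T\theta_0}(u)\le I_{T\theta_0}(h)\le Ce_0\omega(B)$. Suppose that $\HH(S_u)>0$.
Take $y\in K_u\cap B$, and let $s:=(r-d(x,y))/2$. In $B(y,s)$, the function $T\theta_0$ is comparable to
$t:=T(r/s)^Q$. By \eqref{eq:E} and \eqref{eq:Q},
\[
c\le F(t^{-1/p}u,B(y,s))\le\frac{CI_{T\theta_0}(u)}{t\,\omega(B(y,s))}\le\frac C{C_1},
\]
which is false for large $C_1$. So $\HH(S_u)=0$, and $u\in N^{1,p}(2B)$ by Proposition \ref{prop:fill}(b).
Now \eqref{eq:stable} follows from the $p$-harmonicity of $h$.

For $0<\tau\le1/100$, apply Lemma \ref{lem:cut} to the ball $\tau B$, and let
$u_\tau:=h\chi_{X\setminus B(x,\rho)}\in\mathcal A$. Testing \eqref{eq:stable} with $u_\tau$ gives
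$\int_{\tau B}g_h^p\,d\mu\le CT\omega(\tau B)$. That is, $e(h,\tau B)\le Ce_0$.
This is \eqref{eq:Henergy} with $\beta=0$, and so $(H_{1-1/p})$ holds.

\emph{Step 2.} Now assume \eqref{eq:D}, and fix $0<\delta<1$. Let $D:=\{d(x,\cdot)\le2\tau r\}$.
Define $\theta:=\delta T$ on $D$ and $\theta:=2T\theta_0$ elsewhere, and let $u$ minimize $I_\theta$.
Suppose that $e(h,\tau B)>C_2\delta e_0$, with a large constant $C_2$. Then
$I_\theta(u)\le I_\theta(u_\tau)<\int_{2B}g_h^p\,d\mu$. By \eqref{eq:stable} we get
$\int\theta\,d\Sigma_u<T\int\theta_0\,d\Sigma_u$, where both integrals are finite. Hence
\[
\int_{2B\setminus D}\theta_0\,d\Sigma_u<\int_D\theta_0\,d\Sigma_u\le2^Q\Sigma_u(D).
\]
Thus $K_u$ meets $D$, and $\HH(S_u)\le C\HH(S_u\cap D)$. The function $T^{-1/p}u$ is a
$(C/\delta,0)$-quasiminimizer in $\frac12B$. We use \eqref{eq:D} at a point of $K_u\cap D$ with radius $r/4$,
and \eqref{eq:upper} in $3\tau B$. This gives
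\[
c(\delta)\,\omega(B)\le\HH(S_u)\le C\HH(S_u\cap D)\le C(\delta)\,\omega(\tau B).
\]
Together with \eqref{eq:gehring}, this implies $e(h,\tau B)\le C(\delta)\tau^\gamma e_0$. So in all cases,
\[
e(h,\tau B)\le\max\{C_2\delta,\,C(\delta)\tau^\gamma\}\,e(h,\sigma B).
\]
Choose $\delta$ and then $\tau$ so that the maximum is at most $1/2$.
By iteration, \eqref{eq:Henergy} holds with some $\beta>0$.
\end{proof}

\section{Applications and a counterexample}\label{sec:examples}

We begin with two classes of spaces in which harmonic functions are Lipschitz.

\begin{corollary}\label{cor:examples}
Let $p=2$. Let $X$ be a Carnot group with its Carnot--Carath\'eodory metric and Haar measure, or a compact
$\RCD(K,N)$ space with $N<\infty$. Then \eqref{eq:D} holds, and a strong solution exists for
every $\Om$ and $f$.
\end{corollary}

\begin{proof}
These spaces are doubling and support a $(1,1)$-Poincar\'e inequality, see \cite{HK,R}.
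In a Carnot group, $g_h$ is the length of the horizontal gradient, so $2$-harmonic functions solve the
sub-Laplace equation. By hypoellipticity, translation and dilation,
$\|g_h\|_{L^\infty(B(x,r))}\le Cr^{-1}\osc_{B(x,2r)}h$. In $\RCD(K,N)$ spaces the same estimate holds for small
$r$ by \cite{J}. Thus $(H_1)$ holds, and we apply Theorems \ref{thm:main} and \ref{thm:equivalence}.
\end{proof}

In the rest of the paper $p=2$ and $X=(\R^2,w\,dx)$ with $1\le w\le L$. This is a quadratic case, with
$g_u=|\nabla u|$. The class $\SBV^2$ consists of the bounded functions in the Euclidean class,
and $\HH$ is comparable to $\HH^1$. The $2$-harmonic functions are the solutions of $\dv(w\nabla h)=0$.
Piccinini and Spagnolo \cite{PS} proved that these satisfy $(H_\alpha)$ with
\[
\alpha:=\frac4\pi\arctan\frac1{\sqrt L}.
\]
Since $\tan(\pi/8)=\sqrt2-1$, we have $\alpha\ge1/2$ exactly when $L\le3+2\sqrt2$.

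It is also shown in \cite{PS} that this exponent is attained by a checkerboard. Let $W(\vartheta):=L$ if
$|\cos\vartheta|>|\sin\vartheta|$, and $W(\vartheta):=1$ otherwise. Let
\[
\varphi(\vartheta):=\cos\alpha\vartheta\ \text{ on }[0,\pi/4],\qquad
\varphi(\vartheta):=\sqrt L\sin\big(\alpha(\pi/2-\vartheta)\big)\ \text{ on }[\pi/4,\pi/2],
\]
extended by $\varphi(-\vartheta)=\varphi(\vartheta)=-\varphi(\pi-\vartheta)$. Then $\varphi$ and $W\varphi'$
are continuous, $(W\varphi')'=-\alpha^2W\varphi$, and $\varphi$ has the sign of $\cos\vartheta$.
We will scatter small copies of the checkerboard densely. The next lemma shows that a copy produces a
singularity in every solution that is nearly affine, with a suitable slope, on a much larger scale.
Write $B_s:=B(0,s)$.

\begin{lemma}\label{lem:model}
Let $b\in\{1,L\}$, and let $a(y):=W(\arg y)$ for $y\in B_1$ and $a:=b$ elsewhere. Let $\xi\in\R^2$ with
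$\xi_1\ne0$. Suppose that $N_k\to\infty$, that $v_k\in W^{1,2}(B_{N_k})$ solves $\dv(a\nabla v_k)=\psi_k$, and that
\[
N_k\|\psi_k\|_\infty\to0,\qquad\fint_{B_{N_k}}|\nabla v_k-\xi|^2\,dy\to0 .
\]
Then there is $c>0$ such that $\int_{B_s}|\nabla v_k|^2\,dy\ge cs^{2\alpha}$ for all large $k$ and all $0<s\le1$.
\end{lemma}

\begin{proof}
Let $v\in W^{1,2}(B_1)$ solve $\dv(a\nabla v)=\psi\in L^\infty$, and in polar coordinates let
$A(s):=\int_0^{2\pi}W\varphi\,v(s,\cdot)\,d\vartheta$. Testing the equation with functions
$\chi(s)\varphi(\vartheta)$ gives
\[
(sA')'-\alpha^2A/s=s\int_0^{2\pi}\psi(s,\cdot)\,\varphi\,d\vartheta .
\]
We also have $\int_0^s|A'(t)|^2t\,dt\le C\int_{B_s}|\nabla v|^2\,dy$, which excludes the homogeneous
solution $s^{-\alpha}$. By variation of constants,
$A'(s)=\alpha\,\mathfrak c(v)s^{\alpha-1}+O(\|\psi\|_\infty s)$, where the number $\mathfrak c(v)$ depends
linearly on $v$. If $\psi=0$, then $A(s)=\mathfrak c(v)s^\alpha$. It follows that
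\begin{equation}\label{eq:coefficient}
|\mathfrak c(v)|s^\alpha\le C\|\nabla v\|_{L^2(B_s)}+C\|\psi\|_\infty s^2,\qquad0<s\le1 .
\end{equation}
So it is enough to show that $\liminf_k|\mathfrak c(v_k)|>0$.

If $\dv(a\nabla v)=b\Delta H$ in $B_N$ and $v-H\in W_0^{1,2}(B_N)$, then testing with $v-H$ gives
\begin{equation}\label{eq:compare}
\|\nabla(v-H)\|_{L^2(B_N)}\le L\|\nabla H\|_{L^2(B_1)} .
\end{equation}
For $i=1,2$, let $V_k^i$ solve $\dv(a\nabla V_k^i)=0$ in $B_{N_k}$ with boundary values $y_i$.
Let $v_k':=v_k-\xi_1V_k^1-\xi_2V_k^2$, and let $H_k$ solve $b\Delta H_k=\psi_k$ with boundary values
$v_k-\xi\cdot y$. The Dirichlet principle and interior estimates for the Poisson equation give
\[
\sup_{B_1}|\nabla H_k|\le C\Big(\fint_{B_{N_k}}|\nabla v_k-\xi|^2\,dy\Big)^{1/2}+CN_k\|\psi_k\|_\infty\to0 .
\]
By \eqref{eq:compare} and \eqref{eq:coefficient}, $\mathfrak c(v_k')\to0$. The function $V_k^2$ is even in
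$y_1$, so $\mathfrak c(V_k^2)=0$.

The function $V_k^1$ is odd in $y_1$, and by the maximum principle it is nonnegative where $y_1>0$.
By \eqref{eq:compare}, $\|\nabla(V_k^1-y_1)\|_{L^2(B_{N_k})}\le C$. Suppose that
$\mathfrak c(V_k^1)\to0$ along a subsequence. A further subsequence converges weakly in
$W^{1,2}_{\loc}(\R^2)$ to a solution $V$ with $\nabla(V-y_1)\in L^2(\R^2)$, $\varphi V\ge0$, and
\[
\int_{B_1}W\varphi V\,dy=\lim_{k\to\infty}\frac{\mathfrak c(V_k^1)}{\alpha+2}=0 .
\]
Thus $V=0$ in $B_1$. By the strong maximum principle, $V=0$ in $\{y_1>0\}$.
This contradicts $\nabla(V-y_1)\in L^2(\R^2)$.
\end{proof}

\begin{proposition}\label{prop:weight}
Let $L>3+2\sqrt2$. Then there is a measurable $w\colon\R^2\to\{1,L\}$ with the following property.
Let $D$ be a disk, and let $u\in W^{1,2}(D)$ with $\psi:=\dv(w\nabla u)\in L^\infty(D)$.
Suppose that for some $M<\infty$,
\begin{equation}\label{eq:morrey}
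\int_{B(x,r)}|\nabla u|^2\,dy\le Mr\qquad\text{whenever }B(x,2r)\subset D .
\end{equation}
Then $u$ is constant.
\end{proposition}

\begin{proof}
Let $\rho_0=s_0=1$. For $k\ge1$, let
\[
R_k:=\rho_{k-1}/2,\qquad\rho_k:=2^{-k}s_{k-1}\rho_{k-1}R_k^2,
\]
and choose $0<s_k<1$ with $\rho_ks_k^{2\alpha-1}\ge k$. This is possible since $\alpha<1/2$.
The disks of generation $k$ are the disks $B(z,\rho_k)$ with $z=4R_k(m,n)$, $m,n\in\mathbb Z$.
Let $w_0:=1$. On a disk of generation $k$, let $w_k(x):=W(\arg(x-z))$ if $m$ is even, and
$w_k(x):=W(\arg(x-z)+\pi/2)$ if $m$ is odd. Elsewhere let $w_k:=w_{k-1}$.
The radii of the disks of generations $l>k$ that meet a given unit disk add up to at most
\begin{equation}\label{eq:radii}
C\sum_{l>k}R_l^{-2}\rho_l\le Cs_k\rho_k .
\end{equation}
In particular, $w_k(x)$ is eventually constant in $k$ for a.e. $x$. Let $w$ be the limit.

The discontinuities of $w_{k-1}$ lie on the boundaries, and on two diameters, of the disks of generations
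less than $k$. These disks have radii at least $R_k$. By \eqref{eq:radii} with $k=0$, the
$10R_k$-neighborhood of this set has area at most $CR_k$ in each unit disk. By the Borel--Cantelli lemma,
for a.e. $x_0$ the function $w_{k-1}$ is constant in $B(x_0,10R_k)$ for all large $k$.

Suppose that $u$ is not constant. We can choose such a point $x_0\in D$ which is also an $L^2$-Lebesgue
point of $\nabla u$, with $\xi:=\nabla u(x_0)\ne0$. Assume that $\xi_1\ne0$; otherwise we use odd $m$ below
and interchange the coordinates. Choose a center $z_k$ of generation $k$, with even $m$, such that
$|z_k-x_0|<5R_k$, and let $D_k:=B(z_k,R_k)$. Along a subsequence, $w_k(z_k+\rho_ky)$ equals the
coefficient $a(y)$ of Lemma \ref{lem:model}, with a fixed $b$, for $|y|<N_k:=R_k/\rho_k$.

Let $u_k$ solve $\dv(w_k\nabla u_k)=\psi$ in $D_k$ with boundary values $u$.
By \eqref{eq:morrey} and \eqref{eq:radii},
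\[
\int_{D_k}|\nabla(u-u_k)|^2\,dx\le L^2\int_{D_k\cap\{w\ne w_k\}}|\nabla u|^2\,dx\le CMs_k\rho_k .
\]
Since $\rho_k\le2^{-k}R_k^2$, we get $\fint_{D_k}|\nabla u_k-\xi|^2\,dx\to0$.
So Lemma \ref{lem:model} applies to $v_k(y):=u_k(z_k+\rho_ky)/\rho_k$, for which
$N_k\|\psi_k\|_\infty\le R_k\|\psi\|_\infty$. Using \eqref{eq:morrey} once more, we obtain
\[
ck\,s_k\rho_k\le c\rho_k^2s_k^{2\alpha}\le\int_{B(z_k,s_k\rho_k)}|\nabla u_k|^2\,dx\le CMs_k\rho_k .
\]
This is impossible for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Let $L\le3+2\sqrt2$. By truncation and Ambrosio's theorem \cite[Theorems 4.7 and 4.8]{AFP}, the functional
\[
\int_\Om w|\nabla u|^2\,dx+\HH^1(S_u)+\int_\Om|u-f|^2\,dx
\]
has a minimizer $u\in\SBV^2(\Om)$. It is a quasiminimizer in $(\R^2,w\,dx)$, and this space satisfies
$(H_{1/2})$. By Corollary \ref{cor:closed}, the pair $(u,K_u)$ is admissible for \eqref{eq:classical} and has
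the same energy. By truncation and Lemma \ref{lem:closed}, no admissible pair has smaller energy.

Let $L>3+2\sqrt2$, and take $w$ from Proposition \ref{prop:weight}. Suppose that $(u,K)$ minimizes
\eqref{eq:classical}. Since $K$ is relatively closed and has finite length, there is a disk
$D\subset\Om\setminus K$. By truncation $u$ is bounded, and it solves $\dv(w\nabla u)=u-f$ in $D$.
Adding a circle to $K$ and setting $u=0$ inside it gives \eqref{eq:morrey}. So $u$ is constant in $D$.
By the equation, $f=u$ is then also constant in $D$, contrary to our assumption.

Finally, let $u$ be a weak solution for $\MS$, and suppose that there is a disk $D\subset\Om\setminus K_u$.
Then $u\in W^{1,2}(D)$ solves $\dv(w\nabla u)=w(u-f)$, and \eqref{eq:upper} gives \eqref{eq:morrey}.
We reach the same contradiction. Thus $K_u=\Om$. If $(v,K)$ were a strong solution, then $v$ would be a
weak solution by the first claim of Theorem \ref{thm:main}. Then $K\supset K_v=\Om$,
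contradicting $\HH(K)<\infty$.
\end{proof}

Letting $L$ decrease to $3+2\sqrt2$, we see that the exponent $1/2$ in Theorem \ref{thm:main} cannot be
replaced by any smaller number, even if one asks only for existence. Note that Theorem \ref{thm:equivalence}
characterizes the uniform density estimates. We do not claim that a H\"older condition is necessary for
existence in each individual space. We also do not know whether $(H_{1-1/p})$ implies \eqref{eq:E} outside
the quadratic case, since our argument at the critical exponent relies on adding harmonic functions.

\end{document}
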